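\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\diam}{{\rm diam}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\al}{{\alpha}}
\newcommand{\la}{{\lambda}}
\newcommand{\La}{{\Lambda}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Groups of surface diffeomorphisms of finite exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Burnside problem for transformation groups asks whether a finitely generated periodic group that acts faithfully on a closed manifold must be finite. The known results for the torus and the sphere assume either an invariant measure or elements of even order. We show that a group of $C^2$ diffeomorphisms of a closed surface that has finite exponent always preserves a probability measure, and is amenable. This solves the bounded Burnside problem for diffeomorphisms of the torus and the Klein bottle. It also shows that free Burnside groups of large odd exponent have no faithful $C^2$ action on any closed surface. On the sphere and the projective plane, the problem is reduced to the case of amenable groups. The main step is a counting argument that takes the place of the closing lemma when one Lyapunov exponent vanishes.
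\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $M$ be a closed connected surface. We write $\Diff^2(M)$ for its group of $C^2$ diffeomorphisms and $\Diff^2_0(M)$ for the identity component. A group $G$ is {\it periodic} if all its elements have finite order, and has {\it finite exponent} if there is $p\ge1$ such that $g^p=1$ for all $g\in G$. By theorems of Burnside and Schur, finitely generated periodic linear groups are finite. Ghys and Farb asked whether the same is true for groups that act faithfully on a compact manifold. Fisher \cite[Question~13.2]{Fi} poses the question for diffeomorphisms, both for periodic groups and for groups of finite exponent. We refer to the second version as the {\it bounded Burnside problem.}

When $\chi(M)<0$ the answer is yes, even for homeomorphisms; see Guelman--Liousse~\cite{GL2}. The other four surfaces have periodic maps that are isotopic to the identity, and here the known results are of two kinds. Those of the first kind exploit involutions: $2$-groups are treated in Guelman--Liousse~\cite{GL1}, Conejeros~\cite{Co} and Chen~\cite{Ch}. Those of the second kind assume an invariant measure. Guelman and Liousse~\cite{GL1} showed that a finitely generated periodic group of homeomorphisms of $T^2$ that preserves a probability measure is finite. Hurtado, Kocsard and Rodr\'iguez-Hertz~\cite{HKR} solved the bounded Burnside problem for smooth area preserving diffeomorphisms of $S^2$. Neither kind of result excludes an action of a free Burnside group of odd exponent on $T^2$ or $S^2$. Such a group has no involutions and, when the exponent is large, is not amenable, so that there is no a priori reason for it to preserve a measure.

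Our main result makes neither assumption.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected surface, and let $G\subset\Diff^2(M)$ be a finitely generated group of finite exponent. Then:
\smallskip

\noindent {\rm (i)} $G$ is amenable.
\smallskip

\noindent {\rm (ii)} $G$ is finite, except possibly if $M$ is the sphere or the projective plane.
\end{thm}

\begin{cor}\label{cor:B}
{\rm (i)} If $m\ge2$ and $p\ge 665$ is odd, the free Burnside group $B(m,p)$ has no faithful $C^2$ action on a closed connected surface.
\smallskip

\noindent {\rm (ii)} If a countable group of finite exponent has property {\rm (T)}, then all its $C^2$ actions on such a surface have finite image.
\end{cor}
\begin{proof}
Adyan~\cite{Ad} showed that $B(m,p)$ is not amenable. (For a recent proof that covers odd $p\ge557$, see \cite{CST}.) An amenable quotient of a discrete group with property (T) is finite.
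\end{proof}

\begin{rmk}\rm
We do not prove finiteness on $S^2$ or $\R P^2$. Theorem~\ref{thm:main} shows that a counterexample there would be an infinite finitely generated amenable group of finite exponent. As far as we know, no such group has been constructed. We also leave open the case of general periodic groups, whose elements may have unbounded order.
\end{rmk}

The real work lies in finding an invariant measure, and this can be done under weaker hypotheses. Call a subgroup $G\subset \Diff^2(M)$ {\it neutral} if no element of $G$ has a hyperbolic fixed point and no element maps a closed embedded disc into its own interior. Periodic groups are neutral. So are groups that act freely, by Brouwer's theorem. Recall that $G$ {\it satisfies a law} if some nontrivial reduced word in a free group becomes trivial under every substitution of elements of $G$.

\begin{thm}\label{thm:measure}
A neutral subgroup of $\Diff^2_0(M)$ that satisfies a law preserves a Borel probability measure on $M$.
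\end{thm}

One can view this as a weak two-dimensional analog of Margulis's theorem~\cite{Ma} that a group of circle homeomorphisms either preserves a probability measure or contains a nonabelian free group.

To explain the difficulty, we recall how the area form is used in \cite{HKR}. If derivatives grow exponentially, one finds a measure for the associated skew product with a nonzero Lyapunov exponent. Preservation of area makes the other exponent nonzero too. Katok's closing lemma then gives an element with a hyperbolic fixed point, which has infinite order. In the absence of an invariant area form the exponents may be $(0,-\la)$, and there need be no hyperbolic fixed point; see \S\ref{s:ex}.

We therefore do not try to close up an orbit. If $G$ is neutral and preserves no measure, then at any given point a long random word $w$ contracts area with overwhelming probability. To contradict $w^p=\id$ it suffices to find $x$ such that $w$ contracts area at each of $x,wx,\dots,w^{p-1}x$. The trouble is that these points depend on $w$, and so might always fall into the small exceptional set of $w$. We cut $w$ into two independent halves and follow a large set of points through them. The set is chosen so that it cannot collapse, and so that it is essentially as large as any such set can be. After each half word it then fills a substantial part of a reference set that depends only on that half. Hence it cannot lie in the exceptional set of the other half. Maximality is used in a somewhat similar way in Friedman's work~\cite{Fr} on the road coloring problem.

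Two of our steps are adapted from \cite{HKR}, namely the use of the closing lemma in Lemma~\ref{le:katok} and the pigeonhole argument in Proposition~\ref{prop:few}.

\section{Random words}\label{s:rw}

This section collects what we need about random products. From now on $G\subset\Diff^2_0(M)$ is a nontrivial group generated by a finite symmetric set $S$ that contains the identity. A {\it random word} of length $n$ is a product $w=s_n\cdots s_1$ of independent letters, each distributed according to the uniform measure $\mu$ on $S$. For any word $w=s_m\cdots s_1$ we write
$$
w_j:=s_j\cdots s_1,\qquad w_{ij}:=s_j\cdots s_{i+1},\qquad 0\le i<j\le m,
$$
and $w_0:=\id$. We use the same symbol for a word and for the diffeomorphism it defines.

Embed $M$ smoothly in some $\R^q$. Distances are Euclidean, and $B(x,\rho)$ is the set of points of $M$ at distance at most $\rho$ from $x$. For small $\rho$ this is a geodesically convex closed disc. We denote by $J_g(x)>0$ the factor by which $g$ multiplies area at $x$.

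\subsection{Stationary measures}

A probability measure $\nu$ on a compact $G$-space is {\it stationary} if $\sum_s\mu(s)\,s_*\nu=\nu$. An ergodic stationary measure on $M$ has Lyapunov exponents $\la_1\ge\la_2$. For $\nu$-almost every $x$, almost surely
$$
\tfrac1m\log\|Dw_m(x)\|\to\la_1,\qquad \tfrac1m\log\|Dw_m(x)^{-1}\|\to-\la_2 .
$$
Moreover
\begin{equation}\label{eq:sum}
\la_1+\la_2=\iint\log J_s(x)\,d\mu(s)\,d\nu(x).
\end{equation}
We shall use the following two theorems.
\medskip

\noindent {\bf Invariance principle} (Ledrappier~\cite{Le}, Crauel~\cite{Cr}; see also Avila--Viana \cite[Theorem~B]{AV}). {\it An ergodic stationary measure on $M$ with $\la_2\ge0$ is $G$-invariant.}
\medskip

\noindent {\bf Closing lemma} (Katok~\cite{Ka}). {\it Suppose that a $C^2$ diffeomorphism of a closed manifold has an ergodic invariant probability measure with no zero Lyapunov exponent. Then every neighborhood of the support of this measure contains a hyperbolic periodic orbit.}

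\begin{lemma}\label{le:katok}
If $G$ is neutral, every ergodic stationary measure on $M$ has a zero exponent.
\end{lemma}
\begin{proof}
We follow \cite[\S3]{HKR}. Let $h$ be a diffeomorphism of $S^2$ with a locally maximal horseshoe $\Omega\cong S^\Z$, such that the sets $\Omega_s$ on which the zeroth symbol equals $s$ lie in disjoint discs. Because the generators are isotopic to the identity, there is a $C^2$ diffeomorphism $(z,x)\mapsto(h(z),f_z(x))$ of $S^2\times M$ with $f_z=s$ for all $z$ near $\Omega_s$. An ergodic stationary measure $\nu$ determines an ergodic invariant measure on $\Omega\times M$, the natural extension of $\mu^{\mathbb N}\times\nu$. Its exponents are $\la_1,\la_2$ together with the two nonzero exponents of the horseshoe.

If $\la_1\la_2\ne0$, the closing lemma gives a hyperbolic periodic orbit close to $\Omega\times M$. By local maximality it lies in $\Omega\times M$. Its return map in the fiber is then an element of $G$ with a hyperbolic fixed point.
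\end{proof}

\begin{cor}\label{cor:exp}
Suppose that $G$ is neutral and preserves no probability measure on $M$. Then $\la_1=0$ for every ergodic stationary measure. Further, there is $\la>0$ such that
$$
\iint\log J_s(x)\,d\mu(s)\,d\nu(x)\le-\la
$$
for every stationary measure $\nu$.
\end{cor}
\begin{proof}
If $\nu$ is ergodic, the invariance principle gives $\la_2<0$, and so $\la_1=0$ by Lemma~\ref{le:katok}. By (\ref{eq:sum}) and the ergodic decomposition, the integral is negative for every stationary measure. It is a continuous function of $\nu$, and the set of stationary measures is compact.
\end{proof}

Since these statements concern all stationary measures, they give estimates that are uniform in the starting point. The argument is standard; cf.\ Breiman~\cite{Br} and Furstenberg--Kifer~\cite{FK}.

\begin{lemma}\label{le:LD}
Let $X$ be a compact metric $G$-space and $\psi:S\times X\to\R$ a continuous function. Suppose that $\iint\psi\,d\mu\,d\nu\le\beta$ for all stationary measures $\nu$ on $X$, and put $\psi_m(x):=\sum_{j=1}^m\psi(s_j,w_{j-1}x)$. Then for each $\eta>0$ there is $c>0$ such that, for all large $n$,
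$$
\PP\bigl(\psi_m(x)>\beta m+\eta n\bigr)\le e^{-cn},\qquad x\in X,\ m\le n .
$$
\end{lemma}
\begin{proof}
There is $K$ such that $\EE\,\psi_K(x)\le(\beta+\eta/2)K$ for all $x$. For otherwise choose a point $x_K$ that violates this inequality for each $K$. Any limit of the measures $\frac1K\sum_{j<K}\mu^{*j}*\delta_{x_K}$ is then stationary, and gives $\psi$ an integral of at least $\beta+\eta/2$.

Now cut the sum $\psi_m(x)$ into blocks of length $K$ and a bounded remainder. Given the earlier letters, each block has expectation at most $(\beta+\eta/2)K$. The deviations of the blocks from their conditional expectations are uniformly bounded martingale differences, and there are at most $n$ of them. By Azuma's inequality, the probability that their sum exceeds $\eta n/4$ is exponentially small in $n$.
\end{proof}

\subsection{Tame words}\label{ss:tame}

The derivatives at different points can be compared by means of the $q\times q$ matrices $A_g(x):=Dg(x)\circ\pi_x$, where $\pi_x$ is the orthogonal projection onto $T_xM$. These satisfy the chain rule, and $\|A_g(x)\|=\|Dg(x)\|$. Given $\La\ge1$, we say that a word $w$ is {\it $\La$-bounded at $x$} if
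$$
\|Dw_{ij}(w_ix)\|\le\La\qquad\mbox{for all } i<j .
$$
Note that if $w$ is $\La$-bounded at $x$ and $w'$ is $\La'$-bounded at $wx$, then $w'w$ is $\La\La'$-bounded at $x$. The next lemma is proved in \S\ref{ss:pre}.

\begin{lemma}\label{le:dist}
There is $L\ge1$ with the following property. Let $w$ be a word of length $m$ that is $\La$-bounded at $x$, and suppose that $d:=|y-x|$ satisfies $4Lm\La^2d\le1$. Then:
\smallskip

\noindent {\rm (i)} $|wy-wx|\le2\La d$ and $|wy-wx-A_w(x)(y-x)|\le4Lm\La^3d^2$;
\smallskip

\noindent {\rm (ii)} $w$ is $2\La$-bounded at $y$, and $\|A_w(y)-A_w(x)\|\le4Lm\La^3d$;
\smallskip

\noindent {\rm (iii)} $J_w(y)\le2J_w(x)$.
\end{lemma}

For the rest of this section we assume the hypotheses of Corollary~\ref{cor:exp}, and fix the constant $\la$ that it provides.

\begin{defn}
A word $u$ of length $n$ is {\bf $\eps$-tame at $x$} if it is $e^{\eps n}$-bounded at $x$ and $J_u(x)\le e^{(\eps-\la)n}$. The set of such points $x$ is denoted by $T_\eps(u)$.
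\end{defn}

We shall measure sets at the scale
$$
r:=e^{-\la n}.
$$
For $X\subset M$, let $N(X)$ be the least number of sets of diameter at most $r$ that cover $X$. This function is monotone and subadditive, and $N(M)=O(r^{-2})$. Here and below the dependence on $n$ is suppressed from the notation. When we say that $n$ is large, the threshold may depend on $S$ and on fixed parameters such as $\eps$, but never on words, points or subsets of $M$.

\begin{prop}\label{prop:tame}
For each $\eps\in(0,\la/100]$ there is $c(\eps)>0$ such that, if $n$ is large and $u$ is a random word of length $n$, then
$$
\EE\,N\bigl(X\smallsetminus T_\eps(u)\bigr)\le e^{-2c(\eps)n}N(X)\qquad\mbox{for all }X\subset M .
$$
\end{prop}
\begin{proof}
We first show that the probability that $u$ is not $\eps/2$-tame at a given point $x$ is exponentially small, uniformly in $x$. For the condition on $J_u$, apply Lemma~\ref{le:LD} to $\psi=\log J_s$ with $\beta=-\la$.

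For the other condition, consider the action of $G$ on the unit tangent bundle and the function $\psi(s,v)=\log|Ds(v)|$. An ergodic stationary measure on this bundle projects to an ergodic stationary measure on $M$. By Birkhoff's theorem the integral of $\psi$ is at most the top exponent of the projected measure, which is $0$. Hence Lemma~\ref{le:LD} applies with $\beta=0$. Take $\eta=\eps/4$, condition on the first $i$ letters of $u$, and apply the lemma to both vectors of an orthonormal basis at $u_ix$. It follows that $\|Du_{ij}(u_ix)\|\le\sqrt2\,e^{\eps n/4}$ outside an event of exponentially small probability. Since there are at most $n^2$ pairs $i<j$, the claim follows.

Now cover $X$ by $N(X)$ subsets of $M$ of diameter at most $r$, and choose a point in each. If $u$ is $\eps/2$-tame at one of the chosen points then, by Lemma~\ref{le:dist}, it is $\eps$-tame on the whole of the corresponding subset. Thus $N(X\smallsetminus T_\eps(u))$ is at most the number of chosen points at which $u$ is not $\eps/2$-tame.
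\end{proof}

\section{The main argument}\label{s:main}

We now prove Theorems~\ref{thm:measure} and~\ref{thm:main}. The proofs use two local estimates, Propositions~\ref{prop:nc} and~\ref{prop:few}, which are established in \S\ref{s:est}.

\subsection{Sets that cannot collapse}

In this subsection and the next we continue to assume that $G$ is neutral and preserves no probability measure.

\begin{lemma}\label{le:disc}
For each small $r$ there is a disc $D=B(z,r)$ such that $\diam gD\ge r/2$ for all $g\in G$.
\end{lemma}
\begin{proof}
Suppose not, and let $Y\subset M$ be a finite $r/4$-dense set. For each $y\in Y$ there is $g_y\in G$ such that $g_yB(y,r)$ has diameter less than $r/2$. This set then lies in $B(y',3r/4)$ for some $y'\in Y$. The map $y\mapsto y'$ has a cycle. Composing the elements $g_y$ around this cycle, we obtain an element of $G$ that maps some $B(y,r)$ into $B(y,3r/4)$. This contradicts neutrality.
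\end{proof}

For each large $n$, fix such a disc $D$ with $r=e^{-\la n}$. Let $Z_\eps$ be the union of its small images:
$$
Z_\eps:=\bigcup\,\bigl\{gD\ :\ g\in G,\ \diam gD\le e^{\eps n}r\bigr\}.
$$
At a point of $Z_\eps$, a word with small expansion cannot strongly contract both directions. The next result says that, once one direction has been contracted, the size of a set can hardly decrease any further.

\begin{prop}\label{prop:nc}
Fix $K\ge1$ and $\eps\in(0,\la/50]$. Let $n$ be large and put $\La=e^{\eps n}$. Suppose that $f,u$ are words of total length at most $Kn$ and that $Q\subset Z_\eps$. If at each $x\in Q$ the word $uf$ is $\La$-bounded and $J_f(x)\le\La r$, then
$$
N(ufQ)\ge\La^{-19}N(fQ).
$$
\end{prop}

For each word $u$ of length $n$ we define the {\it reference set}
$$
R_\eps(u):=u\bigl(Z_\eps\cap T_\eps(u)\bigr).
$$
When $\eps$ is small and $n$ is large some reference set is nonempty, because $D\subset Z_\eps$ and Proposition~\ref{prop:tame} provides a word that is $\eps$-tame at the center of $D$. Hence the numbers
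$$
\al(\eps):=\limsup_{n\to\infty}\ \frac1n\,\log\,\max_{u\in S^n}N\bigl(R_\eps(u)\bigr)
$$
lie in $[0,2\la]$. They are nondecreasing in $\eps$, and we put
$$
\al:=\lim_{\eps\to0}\al(\eps).
$$
We shall not need to know the value of $\al$.

\subsection{Existence of an invariant measure}

The following result is the heart of the paper. Observe that only {\it consecutive} words are required to be independent, so that the same word may occur many times.

\begin{prop}\label{prop:chain}
Fix $\ell\ge1$. For each $n$, let $u_1,\dots,u_\ell$ be random words of length $n$, defined on one probability space, such that $u_{k-1}$ and $u_k$ are independent for $2\le k\le\ell$. Then for infinitely many $n$ there is a positive probability that
$$
J_{u_\ell\cdots u_1}(y)<1\qquad\mbox{for some } y\in M .
$$
\end{prop}
\begin{proof}
Put $\eps_\ell=\la/100$. Since $\al(\eps)\to\al$, we may choose positive numbers $\eps_{\ell-1},\dots,\eps_0$ in turn so that
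\begin{equation}\label{eq:eps}
2\eps_{k-1}\le\eps_k,\qquad \al(2\eps_{k-1})+100\,\eps_{k-1}\le\al+c(\eps_k),\qquad 1\le k\le\ell .
\end{equation}
Because $\al(\eps_0)\ge\al$, there are infinitely many $n$ for which some word $u_0$ of length $n$ satisfies
\begin{equation}\label{eq:u0}
N\bigl(R_{\eps_0}(u_0)\bigr)\ge e^{(\al-\eps_0)n}.
\end{equation}
Take such an $n$ to be large, and fix $u_0$. Since $u_0$ is not random, $u_1$ is independent of it.

For $1\le k\le\ell$, condition on $u_{k-1}$ and apply Proposition~\ref{prop:tame} to the word $u_k$ and the set $X=R_{2\eps_{k-1}}(u_{k-1})$. By the definition of $\al(\cdot)$ we have $N(X)\le e^{(\al(2\eps_{k-1})+\eps_{k-1})n}$. Therefore Markov's inequality and (\ref{eq:eps}) show that, with probability at least $1-e^{-c(\eps_k)n}$,
\begin{equation}\label{eq:bad}
N\bigl(R_{2\eps_{k-1}}(u_{k-1})\smallsetminus T_{\eps_k}(u_k)\bigr)\le e^{(\al-99\eps_{k-1})n}.
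\end{equation}
With positive probability (\ref{eq:bad}) holds for all $k$. We fix any words $u_1,\dots,u_\ell$ for which it does. The rest of the proof is deterministic.

Let $f_k:=u_k\cdots u_1u_0$, and define
$$
Q_0:=Z_{\eps_0}\cap T_{\eps_0}(u_0),\qquad
Q_k:=\bigl\{x\in Q_{k-1}\ :\ f_{k-1}x\in T_{\eps_k}(u_k)\bigr\}.
$$
Note that $\eps_0+\dots+\eps_k\le2\eps_k$, and that each $u_k$ contracts area on $T_{\eps_k}(u_k)$. Hence, for all $x\in Q_k$,
\begin{equation}\label{eq:fk}
f_k\mbox{ is $e^{2\eps_kn}$-bounded at }x,\qquad J_{f_k}(x)\le e^{\eps_0n}r .
\end{equation}
We claim that for $0\le k\le\ell$
\begin{eqnarray}
\label{eq:in} && f_kQ_k\subset R_{2\eps_k}(u_k),\\
\label{eq:big} && N(f_kQ_k)\ge e^{(\al-90\eps_k)n}.
\end{eqnarray}
When $k=0$ both statements follow from (\ref{eq:u0}) and the equality $f_0Q_0=R_{\eps_0}(u_0)$.

Consider (\ref{eq:in}) for $k\ge1$. A point $x\in Q_k$ lies in some set $gD$ of diameter at most $e^{\eps_0n}r$. By (\ref{eq:fk}) and Lemma~\ref{le:dist}(i),
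$$
\diam f_{k-1}gD\ \le\ 4e^{(2\eps_{k-1}+\eps_0)n}r\ \le\ e^{2\eps_kn}r .
$$
Thus $f_{k-1}x\in Z_{2\eps_k}$. This point also lies in $T_{\eps_k}(u_k)\subset T_{2\eps_k}(u_k)$, which proves (\ref{eq:in}).

We prove (\ref{eq:big}) by induction. By (\ref{eq:in}), the set $f_{k-1}(Q_{k-1}\smallsetminus Q_k)$ is contained in the set that is estimated in (\ref{eq:bad}). Therefore
$$
N(f_{k-1}Q_k)\ \ge\ e^{(\al-90\eps_{k-1})n}-e^{(\al-99\eps_{k-1})n}\ \ge\ \tfrac12\,e^{(\al-45\eps_k)n}.
$$
By (\ref{eq:fk}) we may apply Proposition~\ref{prop:nc} with $f=f_{k-1}$, $u=u_k$, $Q=Q_k$ and $\eps=2\eps_k$. This gives
$$
N(f_kQ_k)\ \ge\ \tfrac12\,e^{(\al-45\eps_k-38\eps_k)n}\ \ge\ e^{(\al-90\eps_k)n},
$$
as claimed.

In particular $Q_\ell$ is not empty. If $x\in Q_\ell$, then $u_k$ contracts area at $f_{k-1}x$ for each $k\ge 1$. Hence we may take $y=u_0x$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:measure}.}
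The space of probability measures on $M$ is compact, and the measures preserved by a given element form a closed subset. Hence we may assume that $G$ is finitely generated. Suppose that it preserves no probability measure.

Let $v$ be a nontrivial reduced word in the variables $t_1,\dots,t_m$ that is a law of $G$. Take independent random words $a_1,b_1,\dots,a_m,b_m$ of length $n$ and substitute $t_i=b_ia_i$. This expresses the identity as a product
$$
u_\ell\cdots u_1=\id,
$$
where $\ell$ is twice the length of $v$ and each $u_k$ is one of $a_i^{\pm1},b_i^{\pm1}$. Since $S$ is symmetric, each $u_k$ is a random word of length $n$. Two consecutive factors could come from the same $a_i$ or the same $b_i$ only if $v$ contained $t_it_i^{-1}$ or $t_i^{-1}t_i$. Hence consecutive factors are independent. Proposition~\ref{prop:chain} now implies that the identity map contracts area at some point, which is absurd.
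\hfill$\Box$

\subsection{Amenability and finiteness}

We no longer assume that $G$ has no invariant measure. The remaining ingredient is the fact that a group of finite exponent has few elements with small distortion at a given point.

\begin{prop}\label{prop:few}
Suppose that $G$ has finite exponent. There is a constant $C$, depending only on $q$, such that the following holds. Fix $\eps>0$, let $n$ be large, and put $\La=e^{\eps n}$. Given $x\in M$, let $W$ be the set of words $w$ of length $n$ such that $w$ is $\La$-bounded at $x$ and $w^{-1}$ is $\La$-bounded at $wx$. Then the words in $W$ represent at most $\La^C$ elements of $G$.
\end{prop}

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
If $M$ is not orientable, then $G$ lifts isomorphically to a group of orientation preserving diffeomorphisms of the orientation cover. So we may assume that $M$ is orientable. The mapping class group of $M$ is virtually torsion free, and hence the image of $G$ in it is finite. After passing to a subgroup of finite index, we may therefore assume that $G\subset\Diff^2_0(M)$. By Theorem~\ref{thm:measure}, $G$ preserves a probability measure $\nu$, which we may take to be ergodic.

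Consider (ii). If $M$ has genus at least $2$, then $\Diff^2_0(M)$ is torsion free and $G$ is trivial. If $M=T^2$, then $G$ is finite by the theorem of Guelman--Liousse~\cite{GL1} quoted in \S\ref{s:intro}. (See also \cite[Theorem~1.5]{HKR}.)

Now consider (i). Because $\nu$ is invariant and $J_{s^{-1}}(sx)=J_s(x)^{-1}$, the contributions of $s$ and $s^{-1}$ to (\ref{eq:sum}) cancel. Thus $\la_1+\la_2=0$, and Lemma~\ref{le:katok} gives $\la_1=\la_2=0$. Hence there is a point $x$ with the following property. For each $\eps>0$ and all sufficiently large $n$, a random word $w$ of length $n$ satisfies
$$
\|Dw_j(x)^{\pm1}\|\le e^{\eps n/2}\qquad\mbox{for all }j\le n
$$
with probability at least $1/2$. All such words belong to the set $W$ of Proposition~\ref{prop:few}. Therefore $\mu^{*n}$ gives mass at least $1/2$ to a set of at most $e^{C\eps n}$ elements. By symmetry and the Cauchy--Schwarz inequality,
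$$
\mu^{*2n}(\id)=\sum_{g\in G}\mu^{*n}(g)^2\ \ge\ \tfrac14\,e^{-C\eps n}.
$$
Since $\eps$ is arbitrary, the random walk has spectral radius $1$. By Kesten's criterion~\cite{Ke}, this means that $G$ is amenable.
\hfill$\Box$

\section{Distortion estimates}\label{s:est}

It remains to prove Lemma~\ref{le:dist} and Propositions~\ref{prop:nc} and~\ref{prop:few}.

\subsection{Preliminaries}\label{ss:pre}

Since the generators are of class $C^2$, there is $L\ge1$ such that the functions $A_s$ and $\log J_s$ are $L$-Lipschitz and
$$
|sy-sx-A_s(x)(y-x)|\le L|y-x|^2,\qquad s\in S,\ x,y\in M .
$$

\noindent{\bf Proof of Lemma~\ref{le:dist}.}
Write $x_j=w_jx$ and $y_j=w_jy$. Put $A_{ij}=A_{w_{ij}}(x_i)$ and $A'_{ij}=A_{w_{ij}}(y_i)$ for $i<j$, and let $A_{jj}=A'_{jj}$ be the identity matrix. Then
$$
y_j-x_j=A_{0j}(y-x)+\sum_{i=1}^jA_{ij}E_i,\qquad\mbox{where } |E_i|\le L|y_{i-1}-x_{i-1}|^2 .
$$
If $|y_i-x_i|\le2\La d$ for all $i<j$, the sum has norm at most $4Lm\La^3d^2\le\La d$. By induction $|y_j-x_j|\le2\La d$ for all $j$, and (i) follows.

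Next, we have the telescoping identity
$$
A'_{ij}-A_{ij}=\sum_{k=i+1}^jA_{kj}\,\bigl(A'_{k-1,k}-A_{k-1,k}\bigr)\,A'_{i,k-1}.
$$
The middle factors have norm at most $2L\La d$. If $\|A'_{i,k-1}\|\le2\La$ for all $i<k\le j$, the sum has norm at most $4Lm\La^3d\le\La$. Thus (ii) follows by induction on $j$. Finally,
$$
|\log J_w(y)-\log J_w(x)|\le 2Lm\La d\le\tfrac12,
$$
which gives (iii).
\hfill$\Box$
\medskip

In the next two proofs $\La=e^{\eps n}$, so that $n=o(\La)$. All implied constants are independent of the words and points involved.

\subsection{Proof of Proposition~\ref{prop:nc}}

Put $F:=uf$ and $\rho:=\La^{-6}$, and fix $x\in Q$. We first show that
\begin{equation}\label{eq:sigma}
\sigma:=\|DF(x)\|\ge\frac1{8\La}.
\end{equation}
The point $x$ lies in a set $gD$ of diameter at most $\La r$. Since $\diam FgD\ge r/2$ by Lemma~\ref{le:disc}, there is $y\in gD$ with $|Fy-Fx|\ge r/4$. Lemma~\ref{le:dist}(i) then gives
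$$
r/4\le\sigma\La r+O(n\La^5r^2).
$$
Because $\eps\le\la/50$, the last term is $o(r)$. This proves (\ref{eq:sigma}).

We next claim that
\begin{equation}\label{eq:colip}
|fy-fz|\le r+40\La^2\,|Fy-Fz|\qquad\mbox{for all } y,z\in B(x,\rho).
\end{equation}
Choose a linear function $\xi$ on $\R^q$ of norm $1$ such that $\phi:=\xi\circ F$ has $|d\phi(x)|=\sigma$. Orthogonal projection to $T_xM$ gives coordinates $(t_1,t_2)$ on $M$ centered at $x$. We rotate them so that $d\phi(x)=\sigma\,dt_1$. Let $U$ be the square $|t_1|,|t_2|\le2\rho$, and note that these coordinates distort lengths on $U$ by a factor $1+o(1)$.

By Lemma~\ref{le:dist}, at each point of $U$ the word $F$ is $2\La$-bounded, $J_f\le2\La r$, and
$$
|d\phi-\sigma\,dt_1|=O(n\La^3\rho)=o(\sigma).
$$
Hence the level curves of $\phi$ in $U$ are graphs over the $t_2$-axis with slope $o(1)$. We can therefore join $y$ to $z$ inside $U$ by a path with two pieces. The first is an arc of a level curve, of length at most $3\rho$. The second is a segment on which $t_2$ is constant, of length at most
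$$
2\,|\phi(y)-\phi(z)|/\sigma\ \le\ 16\La\,|Fy-Fz| .
$$
Since $\|Df\|\le2\La$ on $U$, the image under $f$ of the second piece has length at most $32\La^2|Fy-Fz|$.

To deal with the first piece, write $\phi=\theta\circ f$, where $\theta:=\xi\circ u$. Then $|d\theta|\le2\La$ on $fU$. Let $\tau$ be a unit tangent vector to the level curve and $\tau'$ a unit normal vector. The vector $Df(\tau)$ lies in $\ker d\theta$, while the component of $Df(\tau')$ orthogonal to $\ker d\theta$ has length $|d\phi|/|d\theta|$. Computing the area spanned by these two vectors, we find that
$$
|Df(\tau)|=J_f\,\frac{|d\theta|}{|d\phi|}\le 2\La r\cdot\frac{2\La}{\sigma/2}\le64\La^3r .
$$
So the image of the first piece has length $O(\La^3r\rho)=o(r)$. This proves (\ref{eq:colip}).

Now cover $Q$ by $O(\La^{12})$ discs $B(x,\rho)$ with centers in $Q$, and cover $FQ$ by $N(FQ)$ sets $V$ of diameter at most $r$. By (\ref{eq:colip}), each set $f\bigl(B(x,\rho)\cap F^{-1}V\bigr)$ has diameter at most $\La^3r$. Since it lies in the surface $M$, it can be covered by $O(\La^6)$ sets of diameter at most $r$. Thus $N(fQ)=O(\La^{18})\,N(FQ)$, which implies the result.
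\hfill$\Box$

\subsection{Proof of Proposition~\ref{prop:few}}

Suppose that $g^p=\id$ for all $g\in G$. The pairs $(wx,A_w(x))$ with $w\in W$ lie in a ball of radius $O(\La)$ in $\R^{q+q^2}$. Hence we may divide $W$ into at most $\La^C$ classes so that any two words $w,v$ in the same class satisfy
$$
|wx-vx|\le\La^{-8},\qquad\|A_w(x)-A_v(x)\|\le\La^{-8}.
$$
It suffices to show that $h:=v^{-1}w$ is then the identity.

Again let $\rho:=\La^{-6}$, and take $y\in B(x,\rho)$. Lemma~\ref{le:dist}, applied to $w$ at $x$, gives
$$
|wy-vx|\le3\La^{-5},\qquad \|A_w(y)-A_v(x)\|=O(n\La^{-3}).
$$
The same lemma, applied to $v^{-1}$ at $vx$, then gives
$$
\|A_{v^{-1}}(wy)-A_{v^{-1}}(vx)\|=O(n\La^{-2}),\qquad |hx-x|\le2\La^{-7}.
$$
All four matrices here have norm at most $2\La$, and $A_{v^{-1}}(vx)A_v(x)=\pi_x$. Therefore
$$
A_h(y)=A_{v^{-1}}(wy)A_w(y)=\pi_x+O(n\La^{-1})=\pi_y+o(1).
$$
It follows that the displacement $\delta(y):=hy-y$ has Lipschitz constant $o(1)$ on $B(x,\rho)$. Since $|\delta(x)|=o(\rho)$, we also have $|\delta|=o(\rho)$ on this disc.

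Let $y\in B(x,\rho/2)$. Then the points $y,hy,\dots,h^py$ all lie in $B(x,\rho)$, and
$$
|\delta(h^{i+1}y)-\delta(h^iy)|=o(1)\,|\delta(h^iy)|,\qquad 0\le i<p .
$$
Hence
$$
0=|h^py-y|=\Bigl|\sum_{i=0}^{p-1}\delta(h^iy)\Bigr|\ge\bigl(p-o(1)\bigr)\,|\delta(y)| .
$$
Thus $h$ is the identity on $B(x,\rho/2)$. By Newman's theorem~\cite{Ne}, a periodic homeomorphism of a connected manifold that fixes a nonempty open set pointwise is the identity. So $h=\id$.
\hfill$\Box$

\section{Examples}\label{s:ex}

We end with two elementary examples on the torus $\R P^1\times S^1$. They indicate what can and cannot be expected of neutral groups.
\medskip

\noindent (i) Let $G={\rm PSL}_2(\Z)$ act projectively on the first factor and trivially on the second. Every fixed point has $1$ as an eigenvalue, and so is not hyperbolic. Suppose that $g\in G$ mapped a closed disc into its interior. Then $g$ would have a fixed point in the disc, and so its obvious lift to $\R P^1\times\R$ would map a lift of the disc into its interior. This is impossible, since the lift preserves the second coordinate. Thus $G$ is neutral. It preserves no probability measure, and so the law cannot be omitted from Theorem~\ref{thm:measure}. This example also shows that the situation of Corollary~\ref{cor:exp} does occur, so that no closing lemma that produces hyperbolic points could replace Proposition~\ref{prop:chain}.
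\medskip

\noindent (ii) Let $\Z$ act by the product of a hyperbolic projective map and an irrational rotation. This action is free and the group satisfies a law, so Theorem~\ref{thm:measure} applies. However, all invariant probability measures are supported on two circles, and derivatives grow exponentially. Hence the hypotheses of Theorem~\ref{thm:measure} do not imply the uniform subexponential growth of derivatives on which the conformal argument of \cite{HKR} depends. This is why our proof yields amenability, but not finiteness, on the sphere.

\end{document}
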